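\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mmtheorem}{Theorem \ref{main}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\def\PG{\mathrm{PG}}
\def\F{\mathbb{F}}
\def\Fq{\mathbb{F}_q}
\def\Sym{\mathrm{Sym}}
\def\tr{\mathrm{tr}}
\def\la{\langle}
\def\ra{\rangle}
\def\bM{\overline{M}}
\def\bW{\overline{W}}

\title{The classification of semifield flocks and good eggs\\ in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every semifield flock of a quadratic cone over a finite field of odd order is linear, or of Kantor--Knuth, Cohen--Ganley or Penttila--Williams type. This classifies the commutative semifields of rank two over their middle nucleus, the translation ovoids of $Q(4,q)$, and the eggs with a good element, in every odd characteristic.
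\end{abstract}

\section{Introduction}

This paper concerns eggs, and the flocks and semifields that describe them. An {\em egg} of $\PG(4n-1,q)$ is a set of $q^{2n}+1$ subspaces of dimension $n-1$, any three of which span a $(3n-1)$-space, such that each element lies in a $(3n-1)$-space missing all the others. An element $E$ is {\em good} if every $(3n-1)$-space through $E$ and two further elements contains exactly $q^n+1$ elements.

Good elements of eggs resemble the normal elements of spreads introduced by Rottey and Sheekey \cite{RS}, who showed that $r+1$ normal elements in general position force an $(n-1)$-spread of $\PG(rn-1,q)$, $r>2$, to be Desarguesian. Likewise, two good elements force an egg to lie in a Desarguesian spread \cite{RV}. One good element does not. For $q$ odd, Thas \cite{Thas99} proved that eggs with a good element correspond to semifield flocks. These in turn correspond to the rank two commutative semifields studied by Cohen and Ganley \cite{CG} in 1982. This leads to two equivalent questions:
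\begin{itemize}
\item[] Which eggs in odd characteristic have a good element?
\item[] Is the list of known semifield flocks complete?
\end{itemize}

For a flock over $\F_{q^n}$ with kernel $\Fq$, Ball, Blokhuis and Lavrauw \cite{BBL} showed that only the linear and Kantor--Knuth flocks occur when $q\geq 4n^2-8n+2$. Lavrauw \cite{Lav} roughly halved this bound for $q$ prime. Lavrauw and Rodgers \cite{LR} settled $n=4$, and $n=5$ with $q=3$, by computer. The bounds say nothing when $q$ is fixed and $n$ is large. In particular they never apply to the Cohen--Ganley flocks, or to the sporadic flock obtained in \cite{BLP} from the Penttila--Williams ovoid \cite{PW}, which have $q=3$. We answer both questions for all $q$ and $n$.

\begin{mmtheorem}
Let $\F$ be a finite field of odd order. Every semifield flock over $\F$ is equivalent to a flock $\mathcal{F}(f,g)$ in the following list, where $\mu$ is a non-square of $\F$.
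\begin{itemize}
\item[(i)] Linear or Kantor--Knuth: $g(t)=0$ and $f(t)=-\mu t^\rho$, with $\rho\in\mathrm{Aut}(\F)$.
\item[(ii)] Cohen--Ganley: $\F$ has characteristic $3$, $g(t)=t^3$ and $f(t)=-\mu t^9-\mu^{-1}t$.
\item[(iii)] Penttila--Williams: $|\F|=3^5$, $g(t)=t^{27}$ and $f(t)=-t^9$.
\end{itemize}
\end{mmtheorem}

For the three fields of order $3^3$, $3^4$ and $3^5$ we rely on published computer classifications. The rest of the proof uses no computation. It starts from a comparison of degrees of polynomial functions, in the spirit of Carlitz \cite{Carlitz}. This reduces the problem to two conics in three variables or, in the harder case $q=3$, to three conics in five variables. We control these with the fragments and atoms of Hamidoune's isoperimetric method \cite{Ham}, applied to a dimension function.

Section \ref{prelim} contains the preliminaries, and Section \ref{identity} the polynomial identity on which the proof rests. In Section \ref{large} we show that a flock not of type (i) has kernel $\F_3$. Such flocks are classified in Section \ref{three}. In Section \ref{eggs} we restate the result for eggs, ovoids and semifields.

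\section{Preliminaries}\label{prelim}

\subsection{Semifield flocks and internal points}

Let $f,g:\F\to\F$ be additive. The planes $tX_0+g(t)X_1+f(t)X_2+X_3=0$, $t\in\F$, partition the cone $X_0X_2=X_1^2$ minus its vertex if and only if $g(t)^2-4tf(t)$ is a non-square for all $t\neq0$. They then form the {\em semifield flock} $\mathcal{F}(f,g)$. Put
\[
U=\{(t,g(t),4f(t))\mid t\in\F\},\qquad \varphi(x,y,z)=y^2-xz .
\]

\begin{definition}
An additive subgroup $U$ of $\F^3$ of order $|\F|$ is {\em internal} if $\varphi(u)$ is a non-square for all non-zero $u\in U$. Its {\em kernel} is the largest subfield of $\F$ over which it is a subspace.
\end{definition}

Internal subgroups correspond to semifield flocks. A linear map of $\F^3$ that multiplies $\varphi$ by a non-zero square takes $U$ to an {\em equivalent} subgroup, which defines an equivalent flock. We always denote the kernel by $\Fq$, and write $|\F|=q^n$.

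\begin{theorem}\label{known}
{\rm (a) \cite{Thas87}} If $U$ does not span $\F^3$, then the flock is of type {\rm (i)}.

{\rm (b)} Theorem \ref{main} holds for $q=3$ when $n=3$ {\rm \cite{BTV,LP}} and when $n=4,5$ {\rm \cite{LR}}.
\end{theorem}

We use Weil's bound \cite[Theorem 5.41]{LN}: if $\chi$ is the quadratic character of $\F_r$, and $P\in\F_r[X]$ has degree $D$ and is not a constant times a square, then $|\sum_x\chi(P(x))|\leq(D-1)\sqrt r$. We also need a consequence of Kneser's theorem.

\begin{lemma}\label{kneser}
Let $S\ni0$ generate a finite abelian group $G$. If $X+S=X\cup\{b\}\neq G$ with $b\notin X$, then $|S|=2$.
\end{lemma}
\begin{proof}
Let $H$ be the stabiliser of $X+S$. Kneser's theorem \cite[Theorem 5.5]{TV} gives $|X+S|\geq|X+H|+|S+H|-|H|$. If $H\neq0$, then $X+H=X+S$, so $S\subseteq H$ and $H=G$, a contradiction. So $H=0$ and $|S|\leq2$.
\end{proof}

\subsection{Conjugate forms and tangent bases}

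{\em From now on $U$ is internal and spans $\F^3$.} In particular $n\geq3$.

Let $W$ be the $n$-dimensional $\F$-space of $\Fq$-linear maps $U\to\F$, whose elements we call {\em forms}. Let $\sigma(w)=w^q$ and $G=\mathbb{Z}/n\mathbb{Z}$. For $j\in G$ put $x_j=\sigma^jx$, and similarly $y_j$ and $z_j$. Define
\[
M_j=\la x_j,y_j,z_j\ra,\qquad \varphi_j=y_j^2-x_jz_j\in\Sym^2M_j,\qquad M_J=\sum_{j\in J}M_j .
\]
Each $M_j$ has dimension $3$ and carries the bilinear form $\la\ ,\ \ra_j$ dual to $\varphi_j$. Its isotropic vectors are the {\em tangent forms}, that is, the multiples of
\[
\xi_j(\theta)=x_j+2\theta y_j+\theta^2z_j,\qquad \xi_j(\infty)=z_j .
\]
The plane $\xi_j(\theta)^\perp$ is a {\em tangent pencil}. It consists of the forms vanishing at one point of the conic $\varphi_j=0$. A {\em similitude} $M_i\to M_j$ is a linear bijection preserving the bilinear forms up to a scalar.

For $\theta\in\F\cup\{\infty\}$ the form $t=\xi_0(\theta)$ is injective, since $\varphi$ is a square on its kernel. Hence the forms $t_j=\sigma^jt$ are a basis of $W$, which we call a {\em tangent basis}. When using such a basis we change coordinates so that $x=t$, and write $\Pi_j=\la t_j,y_j\ra$ for the pencil of $t_j$. Up to equivalence, we may still scale $y$ and add a multiple of $t$ to it. The {\em support} $S$ is the least subset of $G$ with $M_0\subseteq\la t_e\mid e\in S\ra$. Note that $0\in S$ and $|S|\geq3$.

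For $J\subseteq G$ define
\[
\lambda(J)=\dim M_J-|J| .
\]
This function is non-negative, translation invariant and submodular: $\lambda(J\cup J')+\lambda(J\cap J')\leq\lambda(J)+\lambda(J')$. Given a tangent basis, call $i\notin J$ {\em extra} for $J$ if $t_i\in M_J$. There are at most $\lambda(J)$ extra indices. If the set $E$ of extra indices has size $\lambda(J)$, then
\begin{equation}\label{sparse}
M_J=\la t_i\mid i\in J\cup E\ra\qquad\text{and}\qquad J+S=J\cup E .
\end{equation}

\begin{lemma}\label{basic}
{\rm (a)} If $H\leq G$ has index $d$, then $U$ contains an $\F_{q^d}$-subspace of $\F^3$ of dimension $|H|-\lambda(G\setminus H)$.

{\rm (b)} We have $\lambda(J)\geq1$ whenever $\emptyset\neq J\neq G$. In particular, $S$ generates $G$.

{\rm (c)} If $j\neq0$, then $\varphi_j$ is not proportional to $\varphi_0$.
\end{lemma}
\begin{proof}
(a) View $U\otimes\F$ inside $\F^3\otimes_{\Fq}\F\cong\bigoplus_{j\in G}\F^3$. Its vectors supported on $H$ form the annihilator of $M_{G\setminus H}$, of dimension $|H|-\lambda(G\setminus H)$. The direct sum of the analogous spaces over all cosets of $H$ is Galois invariant, so it equals $U_0\otimes\F$ with $U_0\leq U$. An element $\alpha\in\F_{q^d}$ acts on component $j$ as $\alpha^{q^j}$, which is constant on each coset. So $\alpha U_0\subseteq U_0$.

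(b) The sets with $\lambda=0$ are closed under union, intersection and translation. So a minimal non-empty one is a coset of a subgroup $H$, and $\lambda(G\setminus H)=0$. By (a) and the definition of the kernel, $H=G$. The last claim follows from $\lambda(\la S\ra)=0$.

(c) Otherwise let $H=\la j\ra$ have index $d$. Then $\dim M_H=3$, and $\varphi(U)\subseteq\mu\F_{q^d}$ for a non-square $\mu$. If $|H|\geq3$, then (b) gives $H=G$ and $n=3$. But a ternary quadratic form over $\Fq$ has a non-trivial zero. If $|H|=2$, take an $\F$-basis of $\F^3$ inside $U$. Its Gram determinant lies in $\mu^3\F_{q^d}^*$, so it is a non-square in $\F$. It also equals $-1/4$ times a square, and $-1$ is a square in $\F$. This is a contradiction.
\end{proof}

\subsection{Reduction modulo generic tangent forms}

Let $s$ be an indeterminate, and for $j\geq0$ put $s_j=s^{q^j}$, $L_j=\F(s_j)$ and $\tau_j=\xi_j(s_j)=\tau_0^{q^j}$. We extend scalars when necessary, and call elements and subspaces of $W$ itself {\em constant}. The extension $L_j/L_{j+1}$ is purely inseparable of degree $q\geq3$. This has two consequences.
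\begin{itemize}
\item[(F1)] If a subspace defined over $L_{j+1}$ contains $\tau_j$, then it contains $M_j$.
\item[(F2)] A subspace or linear map that is defined over $L_j$, and also over a separable extension of $L_{j+1}$, is defined over $L_{j+1}$.
\end{itemize}

Fix $k\in\{2,3\}$ with $2k\leq n+1$, and let $\Sigma=\{k,\ldots,n-k\}$. The remaining indices $1-k,\ldots,k-1$ are called {\em ports}. A bar denotes the image in
\[
\bW=(W\otimes L_0)/\la\tau_j\mid j\in\Sigma\ra .
\]

\begin{lemma}\label{rado}
The forms $\tau_j$, $j\in\Sigma$, are independent, and for every constant subspace $X$,
\[
\dim\overline X=\min_{J\subseteq\Sigma}\big(\dim(X+M_J)-|J|\big).
\]
The same holds with $\Sigma$ replaced by any of its subsets.
\end{lemma}
\begin{proof}
By Rado's theorem \cite{Rado}, the maximum of $\dim(X+\la v_j\mid j\in\Sigma\ra)$ over all $v_j\in M_j$ is $\min_J(\dim(X+M_J)+|\Sigma\setminus J|)$. The relevant minors are multilinear in the $v_j$, and the tangent forms span $M_j$. So the maximum is attained at $v_j=\xi_j(\theta_j)$ with independent indeterminates $\theta_j$. The minors then have degree at most $2$ in each $\theta_j$, and the substitution $\theta_j=s^{q^j}$ is injective on such polynomials. Taking $X=0$ shows that the $\tau_j$ are independent, and the formula follows.
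\end{proof}

Thus $\dim\bW=2k-1$, and for a set $A$ of ports,
\[
r(A):=\dim\bM_A=|A|+\min\{\lambda(Z)\mid A\subseteq Z\subseteq A\cup\Sigma\}.
\]
Applying the lemma to $X+M_A$ gives one more fact. If $X$ is constant and $\overline X\subseteq\bM_A$, then $X\subseteq M_Z$ for some $Z$ attaining this minimum.

\begin{lemma}\label{constant}
Let $Y$ be a subspace defined over $L_{j+1}$, and let $\Sigma'\subseteq\Sigma$ consist of indices at most $j$. If $\Pi=M_b\cap(Y+\la\tau_i\mid i\in\Sigma'\ra)$ is a tangent pencil of $M_b$, then it is defined over $L_{j+1}$. In particular, if $Y$ is constant then so is $\Pi$.
\end{lemma}
\begin{proof}
We use induction on $|\Sigma'|$. Let $i=\min\Sigma'$ and $Y'=Y+\la\tau_l\mid l\in\Sigma',\,l>i\ra$. If $\Pi\subseteq Y'$, we may omit $i$. Otherwise $M_b\cap Y'$ is one-dimensional and defined over $L_{i+1}$. It lies in at most two tangent pencils, given by a quadratic equation, so $\Pi$ is defined over $L_{i+1}$ by (F2). As $Y'+\la\tau_i\ra=Y'+\Pi$, (F1) gives $Y'+\la\tau_i\ra=Y'+M_i$. So we may omit $i$ after replacing $Y$ by $Y+M_i$. For the last claim, let $j$ tend to infinity.
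\end{proof}

\begin{lemma}\label{rigid}
Suppose that, modulo some of the forms $\tau_i$, $i\in\Sigma$, the direct sum $M_{b_1}\oplus\cdots\oplus M_{b_r}$ embeds and contains the image of $M_a$. If the resulting projections $p_l:M_a\to M_{b_l}$ are similitudes, then $w=\sum_lp_l(w)$ for all $w\in M_a$, without reduction.
\end{lemma}
\begin{proof}
Each $w-\sum_lp_l(w)$ is a combination of the $\tau_i$. Suppose that some $\tau_j$ occurs, and take $j$ least. The $p_l$ are then defined over $L_j$. The forms $w$ for which $\tau_j$ does not occur make up a plane. This plane, and the restrictions of the $p_l$ to it, are defined over $L_{j+1}$. A similitude is recovered from its restriction to a plane by extracting at most a square root. So the $p_l$ are defined over $L_{j+1}$, by (F2).

Now take a constant $w$ outside the plane. By (F1), $M_j$ lies in the span of $w-\sum_lp_l(w)$ and the $\tau_i$ with $i>j$. But by Lemmas \ref{basic}(b) and \ref{rado}, $M_j$ has dimension at least $2$ modulo those $\tau_i$.
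\end{proof}

\section{A polynomial identity}\label{identity}

Put $m=(q-1)/2$. For a space $V$ of forms, let $\mathcal{A}(V)$ be the quotient of $\Sym(V)$ by the ideal generated by the $q$-th powers of the elements of $V$. In any basis of $V$, the monomials with all exponents less than $q$ are a basis of $\mathcal{A}(V)$.

\begin{theorem}\label{id}
We have $\varphi_0^{m+1}\varphi_1^m\cdots\varphi_{k-1}^m=0$ in $\mathcal{A}(\bW)$.
\end{theorem}
\begin{proof}
The {\em degree} of a function $U\to L_0$ is the least degree of a polynomial representing it in $\Fq$-coordinates on $U$. Taking $q$-th powers preserves the degree. In this proof write $v_i=(y+sz)^{q^i}$, so that $\varphi_i=v_i^2-\tau_iz_i$. Put $a=n-k$ and $b=n+1-2k$, and consider the homogeneous polynomial
\[
P=\varphi_0^{m+1}\varphi_1^m\cdots\varphi_{k-1}^m\prod_{j\in\Sigma}\tau_j^{q-1},
\]
which has formal degree $2+(q-1)(a+1)$. Since $\varphi^{(q^n-1)/2}=-1$ on $U\setminus\{0\}$, as functions we have
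\[
P=\varphi^{(q^k+1)/2}\,\tau_0^{q^{a+1}-q^k}=-\Big(\varphi^{(q^a+1)/2}\,\tau_0^{q^b-1}\Big)^{q^k}.
\]
We claim that this function has degree at most $2+(q-1)a$. Using $v_i^q=v_{i+1}$, we obtain the telescoping sum
\[
\varphi^{(q^a+1)/2}=v_0v_a-\tau_0z\prod_{j<a}\varphi_j^m+\sum_{i<a}v_0v_i\,(\varphi_i^m-v_i^{q-1})\prod_{i<j<a}\varphi_j^m .
\]
Multiply by $\tau_0^{q^b-1}$. The first term then has degree at most $2+(q-1)b$, and $b\leq a$. Every other term is, for some $i$, the product of $\tau_i$ and a polynomial of degree $1+(q-1)(a-i)$. Moreover $\tau_i\tau_0^{q^b-1}=\tau_b\tau_0^{q^i-1}$ has degree at most $1+(q-1)i$. This proves the claim.

A homogeneous polynomial that represents a function of smaller degree has no monomial with all exponents less than $q$. So $P=0$ in $\mathcal{A}(W\otimes L_0)$. Choosing a basis that contains the $\tau_j$, $j\in\Sigma$, gives the result.
\end{proof}

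\section{Determining the kernel}\label{large}

In this section $k=2$, so $\dim\bW=3$.

\begin{lemma}\label{ternary}
Let $q\geq5$, and let $A,B$ be non-degenerate quadratic forms in three variables. If $A^{m+1}B^m=0$ modulo $q$-th powers of the variables, then $B$ is proportional to $A$.
\end{lemma}
\begin{proof}
Over an algebraic closure, choose coordinates such that $A=y^2-xz$ and $(0,0,1)$ is a common zero. Then $B=\alpha A+\beta yz+\gamma y^2+\delta xy+\varepsilon x^2$.

If $\beta\neq0$, the monomial $x^my^{m+2}z^{2m}$ has coefficient $\pm(m+1)\beta^m$ in $A^{m+1}B^m$. Its exponents are less than $q$, a contradiction. So $\beta=0$, and $\alpha\neq0$ since $B$ is non-degenerate. Now
\[
A^{m+1}B^m=\alpha^mA^q+m\alpha^{m-1}A^{q-1}(\gamma y^2+\delta xy+\varepsilon x^2)+\cdots,
\]
where the omitted terms have degree at least $2$ in $\gamma,\delta,\varepsilon$. The coefficients of $x^{q-1}y^2z^{q-1}$, $x^{q-1}y^3z^{q-2}$ and $x^{q-1}y^4z^{q-3}$ show successively that $\gamma=0$, $\delta=0$ and $\varepsilon=0$.
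\end{proof}

\begin{theorem}\label{kernel}
If $U$ is internal and spans $\F^3$, then $q=3$, and $\lambda(J)\geq2$ whenever $1\leq|J|\leq n-2$.
\end{theorem}
\begin{proof}
We use induction on $n$, for all odd $q$ together. Suppose first that $\lambda(J)=1$ for some $J$ with $1\leq|J|\leq n-2$. By submodularity and Lemma \ref{basic}(b), if two sets with $\lambda=1$ meet and do not cover $G$, then their union and intersection have $\lambda=1$. If some such set has size at most $n/2$, then a smallest one is a coset. Otherwise, the complement of a smallest one is a coset. Since $\lambda(\{0\})=2$, there is a proper non-trivial subgroup $H$, of index $d$ say, with $\lambda(H)=1$ or $\lambda(G\setminus H)=1$.

Suppose that $\lambda(G\setminus H)=1$. Let $U_0\leq U$ be the $\F_{q^d}$-space of dimension $|H|-1$ given by Lemma \ref{basic}(a). For $u\in U\setminus U_0$, every non-zero vector of $U_u=U_0+\F_{q^d}u$ is a multiple of a vector of $U$. So $U_u$ is internal, and by induction it does not span $\F^3$. As $U$ does span $\F^3$, we get $U_0\subseteq\F p$ for some $p\in U_0$.

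For $u\in U\setminus\F p$, the group $U_u$ is of type (i), with $\rho\neq1$ fixing $\F_{q^d}$. It meets $\F p$ in as many vectors as $\rho$ has fixed points. Hence $|H|-1$ divides $|H|$, so $|H|=2$ and $\rho$ is an involution. Therefore $\varphi(u)/\varphi(p)\in\F_{q^d}$. So $\varphi_d$ is a fixed multiple of $\varphi_0$ on $U\setminus\F p$, and hence on $U$. This contradicts Lemma \ref{basic}(c).

Suppose that $\lambda(H)=1$. Then $\dim\bM_0=2$, and the kernel of $M_0\to\bW$ is spanned by a form $w=\sum_{i\in I}\alpha_i\tau_i$, with $I\subseteq H\setminus\{0\}$ and all $\alpha_i\neq0$.

Assume that $w$ is tangent. Let $j=\min I$, and reduce modulo the other $\tau_i$, $i\in I$. Then $M_0$ embeds, and (F1) gives a map $p:M_j\to M_0$ of rank at least $2$. It is defined over $L_{j+2}$, because $j+1\notin H$. The quartic $\la p\xi_j(X),p\xi_j(X)\ra_0$ has the root $s_j$, of degree $q^2>4$ over $L_{j+2}$, so it vanishes identically. Thus $p$ is a similitude, contrary to Lemmas \ref{rigid} and \ref{basic}(c).

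So $w$ is not tangent. Over an algebraic closure, $\bW$ then has a basis $x',y',z'$ with $\bM_0=\la x',z'\ra$ and $\varphi_0=x'z'$. By Theorem \ref{id}, the coefficient of $(x'z')^{m+1}y'^{2m}$ in $\varphi_0^{m+1}\varphi_1^m$ is zero. So $\varphi_1$ vanishes at the point $x'=z'=0$. Since $r(\{0,1\})=3$, the preimage of $\bM_0$ in $M_1$ is a tangent pencil. It is constant by Lemma \ref{constant}. In the corresponding tangent basis, $t_1\in M_Z$ for a set $Z$ with $\lambda(Z)=1$ and $\pm1\notin Z$. By (\ref{sparse}), $Z+S=Z\cup\{1\}\neq G$. Lemma \ref{kneser} gives $|S|=2$, a contradiction.

This proves the bound on $\lambda$, and it follows that $\bM_0=\bM_1=\bW$. If $q\geq5$, then $\varphi_0$ and $\varphi_1$ are proportional in $\bW$ by Theorem \ref{id} and Lemma \ref{ternary}. This again contradicts Lemmas \ref{rigid} and \ref{basic}(c).
\end{proof}

\section{Semifield flocks with kernel $\F_3$}\label{three}

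By Theorems \ref{known} and \ref{kernel}, we may now assume that $q=3$ and $n\geq6$. We take $k=3$, so the ports are $0,\pm1,\pm2$ and $\dim\bW=5$. We abbreviate $r(\{a,b\})$ to $r(a,b)$.

\subsection{Fragments and character sums}

\begin{definition}
A {\em fragment} is a set $J\subseteq G$ with $1\leq|J|\leq n-2$ and $\lambda(J)=2$.
\end{definition}

Submodularity and Theorem \ref{kernel} give the following rule, which we call {\em uncrossing}. If two fragments $J,J'$ meet and $|J\cup J'|\leq n-2$, then $J\cup J'$ and $J\cap J'$ are fragments, and $M_J\cap M_{J'}=M_{J\cap J'}$. By repeated uncrossing, if $J$ is a fragment and $\la J-J\ra\neq G$, then $\la J-J\ra$ is a fragment.

Each $M_a$ embeds in $\bW$, and $r(\{0,1,2\})=5$. Also $r(a,b)\geq4$, with equality if and only if some fragment has exactly the ports $a,b$. Let $Z_a$ be the largest fragment whose only port is $a$. A constant form has its image in $\bM_a$ if and only if it lies in $M_{Z_a}$.

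\begin{lemma}\label{frag}
{\rm (a)} Two independent constant forms are independent in $\bW$. If three independent constant forms are dependent in $\bW$, then they lie in $M_J$ for a fragment $J\subseteq\Sigma$.

{\rm (b)} If $r(1,2)=4$, then $r(0,1)=4$.

{\rm (c)} Let $Z\subseteq\Sigma\cup\{0\}$ be a fragment with a unique longest run of consecutive indices, of length at least $2$. Then $\{0,1\}$ is a fragment.
\end{lemma}
\begin{proof}
(a) follows from Lemma \ref{rado} and Theorem \ref{kernel}.

(b) Let $J$ be a minimal fragment with ports $1,2$. The ports of $J-1$ are $0,1$ and possibly $2$. If $2\in J-1$, then $J\cap(J-1)$ is a smaller fragment with ports $1,2$. So $r(0,1)=4$.

(c) The set $Z\cup(Z+1)$ misses $-1$ and $2$. So we may repeatedly replace $Z$ by $Z\cap(Z+1)$, until only two consecutive indices remain.
\end{proof}

\begin{lemma}\label{weil}
Let $n=2\nu$. There is no tangent basis in which either

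{\rm (a)} $y\in\la t_0,t_\nu\ra$ and $S\subseteq\{0,\nu,e,e+\nu\}$ for some $e$; or

{\rm (b)} $\varphi=t_\eta^2+t_0(\alpha t_0+\gamma t_\nu)$ with $\eta=\pm1$.
\end{lemma}
\begin{proof}
Put $R=3^\nu\geq27$, and in this proof write $\bar t=t^R$. Let $A,B\in\F$ and $j\in\{2,4\}$, and suppose that $A+BX^j$ is a non-square for all $X\in\F_R^*$. We claim that $A\bar B=\bar AB$. If not, then $(A+BX^j)(\bar A+\bar BX^j)$ is square-free over $\F_R$ and takes non-square values on $\F_R^*$. Weil's bound gives $R-2\leq(2j-1)\sqrt R$. This fails unless $(j,R)=(4,27)$. In $\F_{27}$ the fourth powers are the squares, so there we may take $j=2$. The claim follows.

Below, $w=\bar t/t$, which takes $R+1$ values.

(a) Write $\varphi=A+B$, with $A=t_\nu^2+\beta t_0t_\nu+\alpha t_0^2$ and $B=t_0(\gamma t_e+\delta t_{e+\nu})$. Here $(\gamma,\delta)\neq(0,0)$. As $S$ generates $G$, we may take $0<e<\nu$ coprime to $\nu$. Put $E=3^e$. For $X\in\F_R^*$ we have $\varphi(Xt)=X^2(A+BX^{E-1})$, and $X^{E-1}$ ranges over the squares. By the claim,
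\[
w(w^2+\beta w+\alpha)(\bar\gamma w^E+\bar\delta)=(1+\bar\beta w+\bar\alpha w^2)(\gamma+\delta w^E).
\]
Since $E+3\leq R$, this is a polynomial identity. Comparing degrees gives $\gamma=0$, and then $E=3$, $\alpha=\beta=0$ and $\delta=\bar\delta$. So $\varphi=\bar t^{\,2}(1+\delta t\bar t)$, which vanishes for some $t\neq0$.

(b) Here $\gamma\neq0$. Replace $t$ by $Xt$ if $\eta=1$, and by $X^3t$ if $\eta=-1$. The claim with $j=4$ gives $w(\bar\alpha w+\bar\gamma)=w^{2\cdot3^\eta}(\alpha+\gamma w)$. After cubing if $\eta=-1$, this is a non-trivial polynomial equation of degree at most $7$, a contradiction.
\end{proof}

\subsection{Three conics in five variables}

Let $\tr:\Sym^2M_0\to\F$ be the linear map with $\tr(ww')=\la w,w'\ra_0$. In the next lemma we work in $\bW$ over an algebraic closure of $L_0$, and we allow $\varphi_1$ and $\varphi_2$ to be rescaled.

\begin{lemma}\label{types}
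One of the following holds, where $\{b,c\}=\{1,2\}$.
\begin{itemize}
\item[{\rm (A)}] The spaces $\bM_0,\bM_1,\bM_2$ meet pairwise in the same one-dimensional space $\la w\ra$. The form $w$ is tangent in all three, and its three tangent pencils span a $3$-dimensional space.
\item[{\rm (B)}] $\bW=\bM_0\oplus\la u,v\ra$, $\varphi_b=uv+\ell^2$ and $\varphi_c=u^2+\Gamma$, where $\ell\in\bM_0$, $\Gamma\in\Sym^2\bM_0$ and $\tr\,\Gamma=0$.
\item[{\rm (C)}] $\bM_b\cap\bM_0=\la w_b\ra$, where $w_b$ is a tangent form of $M_b$ with pencil $\bM_b\cap(\bM_0+\bM_c)$. The space $\bM_c\cap\bM_0$ is the pencil of a tangent form $w_c$ of $M_c$, and $\la w_1,w_2\ra_0=0$.
\item[{\rm (D)}] For $i=1,2$, the space $\bM_i\cap\bM_0$ is the pencil of a tangent form $w_i$ of $M_i$, and $\la w_1,w_2\ra_0=0$.
\end{itemize}
\end{lemma}
\begin{proof}
In $\mathcal{A}(M_0)$ we have $\varphi_0^2=xy^2z+x^2z^2$. Multiplication by this element is injective in degree $1$, and sends a quadratic $\Gamma$ to $\tr(\Gamma)\,x^2y^2z^2$. Choose a complement $\la u,v\ra$ to $\bM_0$. Write $\varphi_b=B_0+B_1+B_2$ and $\varphi_c=C_0+C_1+C_2$, where the subscript is the degree in $\bM_0$. Theorem \ref{id} says that $\varphi_0^2\varphi_1\varphi_2=0$. Hence, modulo $u^3$ and $v^3$,
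\begin{equation}\label{eqs}
B_0C_0=0,\qquad B_0C_1+B_1C_0=0,\qquad \tr(B_2)C_0+\tr(C_2)B_0+\tr(B_1C_1)=0 .
\end{equation}

Suppose that $B_0$ has rank $2$ for some choice of $b$. We may choose $u,v$ such that $\varphi_b=uv+\ell^2$. Then (\ref{eqs}) gives $C_0=\alpha u^2+\beta v^2$, $C_1=0$ and $\tr\,C_2=0$. Here $C_0\neq0$, since $\bM_c\neq\bM_0$. If $\alpha\beta\neq0$, then $r(1,2)=4$ and $r(0,1)=5$, contrary to Lemma \ref{frag}(b). So (B) holds. From now on, $B_0$ and $C_0$ have rank at most $1$.

Suppose that $r(0,b)=5$ for some choice of $b$. We may take $\varphi_b=u^2+vw$ with $w\in\bM_0$. Then (\ref{eqs}) gives
\[
C_0=\alpha u^2,\qquad C_1=2u\ell-\alpha vw,\qquad \la w,\ell\ra_0=0,\qquad \alpha\la w,w\ra_0=0,
\]
for some $\ell\in\bM_0$. If $\alpha=0$, then (C) holds with $w_b=w$ and $w_c=\ell$. Otherwise scale so that $\alpha=1$. Since $\varphi_c$ has rank $3$, it equals $(u+\ell)^2-w(v+\ell')$ with $\ell'\in\bM_0$. So $r(0,c)=5$, and $r(1,2)=5$ by Lemma \ref{frag}(b). Hence $\ell\notin\la w\ra$. The three pencils of $w$ are $\la w,\ell\ra$, $\la w,u\ra$ and $\la w,u+\ell\ra$, so (A) holds.

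Finally, suppose that $r(0,1)=r(0,2)=4$. Choose $u\in\bM_b$ and $v\in\bM_c$. Then $B_0=\alpha u^2$, $B_1=uw_b$, $C_0=\beta v^2$ and $C_1=vw_c$. The first two equations of (\ref{eqs}) give $\alpha\beta=0$ and $\alpha w_c=\beta w_b=0$. Since neither $\bM_b$ nor $\bM_c$ equals $\bM_0$, we get $\alpha=\beta=0$. The third equation gives (D).
\end{proof}

\subsection{Excluding cases (A) and (B)}

\begin{lemma}\label{noA}
Case {\rm (A)} does not occur.
\end{lemma}
\begin{proof}
Let $w$ be proportional to $\xi_i(\theta_i)$ in $\bW$, for $i=0,1,2$. Up to a scalar there is a unique relation
\begin{equation}\label{rel}
\xi_1(\theta_1)-\kappa\,\xi_2(\theta_2)=\sum_{i\in\Sigma}\alpha_i\tau_i
\end{equation}
between $M_1$ and $M_2$.

Suppose that $\alpha_3=0$. Then (\ref{rel}) is the image under $\sigma$ of the unique relation between $M_0$ and $M_1$, so $\theta_1=\theta_0^3$ and $\theta_2=\theta_1^3$. The pencil of $\xi_0(\theta_0)$ is the intersection of $\bM_0$ with the sum of the other two pencils. If $\theta_0$ is defined over $L_j$, then those two pencils are defined over $L_{j+1}$. By Lemma \ref{constant}, so is $\theta_0$. Hence $\theta_0$ is constant. In the corresponding tangent basis, $t_0$ and $t_1$ are dependent in $\bW$, contrary to Lemma \ref{frag}(a).

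So $\alpha_3\neq0$. Let $W'$ be the quotient by $\tau_4,\ldots,\tau_{n-3}$. Then $W'=M_1\oplus M_2$, and the projections $p_i:M_3\to M_i$, $i=1,2$, are defined over $L_4$. By (\ref{rel}), each $p_i(\tau_3)$ is tangent. Applying $\sigma$, we see that $M_1,M_2,M_3$ have configuration (A) in $W'/\la\tau_{n-2}\ra$. In particular $p_i$ has rank at least $2$. If its rank were $2$, then $p_i(\tau_3)$ would span one of at most two tangent directions in the image. That direction would be defined over $L_4$ by (F2), and (F1) would give rank $1$. So $p_i$ is bijective.

In the shifted configuration, let $\xi_3(\theta)$ be the common tangent form, and let $P_1,P_2,P_3$ be the three pencils. They are defined over $L_4$. In $W'$, the form $\tau_{n-2}$ is a sum of tangent forms of $P_1$ and $P_2$. Hence $p_i\xi_3(\theta)$ is the tangent form of $P_i$, and $p_i(P_3)=P_i$. So the binary quartic $\la p_i\xi_3(X),p_i\xi_3(X)\ra_i$ has a double root at $\theta$. It is also divisible by $X^3-s_4$, the minimal polynomial of its root $s_3$. It therefore vanishes, and $p_1,p_2$ are similitudes. By Lemma \ref{rigid}, $M_3\subseteq M_1+M_2$ in $W$. So $M_1+M_2$ is $\sigma$-invariant, and $n=6$.

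Now $M_0,\ldots,M_3$ meet pairwise trivially, except possibly for $M_0$ and $M_3$. By (A), the plane $\la p_1\tau_3,p_2\tau_3\ra$ meets each $M_i$, $0\leq i\leq3$, in a tangent form $\xi_i(\theta_i)$. The $\theta_i$ are fractional linear functions of $s_3$. Specialise $s_3$ in an algebraic closure of $\F$ so that $\theta_1=\theta_0^3$, and let $\Lambda$ be the resulting plane. Only one plane through $\xi_1(\theta_1)$ meets both $M_2$ and $M_3$, so $\sigma\Lambda=\Lambda$. Then $\sigma^6$ fixes $\Lambda\cap M_0$, so $\theta_0\in\F\cup\{\infty\}$. Thus $\Lambda$ contains a whole tangent basis, which is absurd.
\end{proof}

\begin{lemma}\label{noB}
Case {\rm (B)} does not occur.
\end{lemma}
\begin{proof}
The space $\bM_b\cap(\bM_0+\bM_c)=\la u,\ell\ra$ is a tangent pencil, so it is constant by Lemma \ref{constant}. Choose the tangent basis in which it is $\Pi_b$, so that $u$ is a multiple of $t_b$. Then $t_b\in M_{Z_c}$. We also have $r(0,b)=5$. The space $E=\bM_0\cap\bM_c$ is the orthogonal complement of $u$ in $\bM_c$, and it is not a tangent pencil.

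If $3\in Z_c$, then $Z_c-1$ is a fragment with ports $c-1$ and $2$. This gives $r(0,b)=4$, using Lemma \ref{frag}(b) when $c=2$. Hence $3\notin Z_c$, so $Z_c-1\subseteq Z_{c-1}$, and the image of $t_{b-1}$ lies in $\bM_{c-1}$.

We have $r(1,2)=5$. For $c=2$ this is Lemma \ref{frag}(b). For $c=1$, the equality $r(1,2)=4$ would give $\Pi_2\subseteq M_{Z_1}$. Then $\Pi_1\subseteq M_{Z_0}$, and $E$ would be a tangent pencil. In particular, $\{0,1\}$ is not a fragment.

Put $\eta=b-c$. We claim that $t_{1+\eta}\in\Pi_1$ in $\bW$. If $c=2$, then $t_0\in\bM_0\cap\bM_1=\la\ell\ra\subseteq\Pi_1$. If $c=1$, then $t_1\in E=u^\perp$, so $u\in t_1^\perp=\Pi_1$. This proves the claim. Note that $r(1,1+\eta)=5$ in both cases.

Suppose that $t_1,y_1,t_{1+\eta}$ are independent in $W$. By Lemma \ref{frag}(a) they lie in $M_J$ for a fragment $J\subseteq\Sigma$. Then $J\cup\{1\}$ is a fragment, and $J+S=J\cup\{1,1+\eta\}$ by (\ref{sparse}). Take $e\in S$ with $1+\eta\in J+e$. If $J+e$ meets $J$, uncrossing shows that $J\cup\{1,1+\eta\}$ is a fragment, which is impossible. So $J+e\subseteq\{1,1+\eta\}$. As $\{0,1\}$ is not a fragment, $J=\{j\}$.

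Thus $S=\{0,1-j,1+\eta-j\}$ and $y_1\in\la t_j,t_1,t_{1+\eta}\ra$. Since $\eta\notin S$, we get $j-1\in S$ and $y\in\la t_0,t_{j-1}\ra$. If $j-1=1-j$, this contradicts Lemma \ref{weil}(a). If $j-1=1+\eta-j$, then $M_j\cap M_{1+\eta}$ contains $t_j$ and $t_{1+\eta}$. So $\{j,1+\eta\}$ and $\{j,1\}$ are both fragments, contrary to $r(1,1+\eta)=5$.

So the three forms are dependent, and we may normalise $y=t_\eta$. Then $u$ is a multiple of $y_c$, we have $E=\la t_c,z_c\ra$, and $\Gamma$ is a multiple of $t_cz_c$.

Let $c=1$. Then $t_1=y_0$, so $\tr\,\Gamma=0$ says that $z_1\in\la t_0,z_0\ra$ in $\bW$. This cannot hold in $W$, as $\{0,1\}$ is not a fragment. So $t_0,z_0,z_1\in M_J$ for a fragment $J\subseteq\Sigma$. The index $0$ is extra for $J$, and so is the index following each run of $J$. Hence $J$ has only one run, and $J=\{j\}$ by Lemma \ref{frag}(c). Now $M_j=\la t_j,t_{j+1},t_0\ra$ and $S=\{0,1,-j\}$. Since $z_0,z_1\in M_j$, we find that $j=n/2$ and that $z$ is a multiple of $t_j$. This contradicts Lemma \ref{weil}(b).

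Let $c=2$. Then $t_2,z_2\in M_{Z_0}$, and the extra indices of $Z_0$ are $-1$ and $2$. The index preceding each run of $Z_0$ is extra. So $M_{Z_0}$ is spanned by the $t_i$ with $i\in\{-1,0\}\cup I$, where $I=\{2,\ldots,j\}$ and $2\leq j\leq n-3$. This space contains $z_0$, and $z_i$ for all $i\in I$. In particular $t_{-1}$ does not occur in $z$. If $t_e$ occurs in $z$ and $e\neq0$, then $e\in I$ and $I+e\subseteq\{-1,0\}\cup I$. So $I+e\subseteq\{-1,0\}$, which forces $n=6$ and $e=3$. This again contradicts Lemma \ref{weil}(b).
\end{proof}

\subsection{Cases (C) and (D)}

In these cases Lemma \ref{constant} allows us to take $w_1$ and $w_2$ to be constant. Both lie in $M_Z$, where $Z=Z_0$. In the tangent basis containing $w_c$ we have $M_c\cap M_Z=\Pi_c$, and $Z\cup\{c\}$ is a fragment. In case (D) this holds for both choices of $c$.

\begin{lemma}\label{subgroup}
If $\{0,1\}$ is not a fragment, then no non-trivial subgroup of $G$ is a fragment.
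\end{lemma}
\begin{proof}
Let $H$ be a minimal counterexample, and put $K=c+H$. We use the tangent basis containing $w_c$, and first show that $|H|=2$.

If $Z\cap K=\emptyset$, then $Z+H$ is a fragment by uncrossing. All of $K$ is extra for it, so $|H|=2$. Otherwise, note that $K$ contains at most one of $-2,-1,b$. By uncrossing, $Z'=Z\cap K$ is a fragment with $\Pi_c\subseteq M_{Z'}$. For $j\in K$, let $N_j$ be the image of $M_j$ in the plane $M_K/\la t_i\mid i\in K\ra$. The $N_j$ are conjugate and span this plane. As $t_c\in M_{Z'}$, they are one-dimensional and all equal for $j\in Z'$. So $\la Z'-Z'\ra\neq H$, and $Z'=\{j\}$ by the minimality of $H$.

Now $\{j,c\}$ is a fragment, so $c-j$ generates $H$ and $N_j\neq N_c$. Hence $\Pi_c=M_j\cap M_c$ lies in $\la t_i\mid i\in K\ra$. It is thus the intersection of that space with $M_c$, and also with $M_j$. So $\Pi_c=\Pi_j$. This plane then contains $t_i$ for all $i\in K$, and again $|H|=2$.

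So $H=\{0,\nu\}\subseteq Z$, with $n=2\nu$. Suppose that $(Z+H)\cup K=G$. Then $n\geq8$, and by maximality $Z$ is $\{0\}\cup\Sigma$, possibly with $c+\nu$ removed. This contradicts Lemma \ref{frag}(c).

So $(Z+H)\cup K$ misses a coset of $H$, and we may uncross freely inside it. Put $Y=Z\cap(Z+\nu)$. The sets $Z\cup K$ and $(Z+\nu)\cup K$ are fragments, and hence so are $Y$ and $Y\cup K$. Thus $M_Y\cap M_K$ is a plane, invariant under $\sigma^\nu$. Intersecting $Y\cup K$ with $Z$ or with $Z\cup\{c\}$ shows that $Y\cup\{c+\nu\}$ or $Y\cup\{c\}$ is a fragment. So this plane lies in $M_c$, and it equals $\Pi_c$.

Therefore $y\in\la t_0,t_\nu\ra$, and $Y+S=Y\cup K$ by (\ref{sparse}). By Lemma \ref{kneser}, applied in $G/H$, the set $S$ lies in two cosets of $H$. This contradicts Lemma \ref{weil}(a).
\end{proof}

\begin{lemma}\label{pair}
The set $\{0,1\}$ is a fragment.
\end{lemma}
\begin{proof}
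Suppose not. We first find a fragment of size $2$. If $Z=\{0\}$, take $\{0,c\}$. Otherwise let $T\subseteq Z$ be a minimal fragment with $|T|\geq2$. Since $T\cup(T+1)$ misses $-1$ and $2$, uncrossing gives $|T\cap(T+1)|\leq1$, and so $2|T|-1\leq n-2$. We may therefore uncross $T$ with any translate that meets it. So distinct translates of $T$ share at most one element. If $T$ had a non-trivial stabiliser it would then be a coset, contrary to Lemma \ref{subgroup}. Hence $|T|(|T|-1)\leq n-1$.

If $|T|\geq3$, then $3|T|-3\leq n-2$. The only possible exception is $n=7$ and $T=\{0,3,4\}$, and this set shares two elements with $T+3$. For distinct $i,j,l\in T$, the union of $T+i-l$ and $T+j-l$ is a fragment meeting $T$ in $\{i,j\}$. Uncrossing contradicts the minimality of $T$. So $|T|=2$.

Thus some $\{0,h\}$ is a fragment. Here $h\neq\pm1$, and $h$ generates $G$ by Lemma \ref{subgroup}. Order $G$ cyclically as $0,h,2h,\ldots$, and call its intervals {\em arcs}. Arcs of size at most $n-2$ are fragments. The planes $E^+=M_0\cap M_h$ and $E^-=M_0\cap M_{-h}$ are distinct, since otherwise they would be $\sigma$-invariant and $\{0,1\}$ would be a fragment.

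Every fragment of size at most $n-3$ is an arc. Otherwise, uncross it with the arc consisting of its shortest gap and the two neighbours of that gap. After translation we get a fragment $\{0,jh\}$ with $2\leq j\leq n-3$. Uncrossing arcs shows that the plane $M_0\cap M_{jh}$ lies in $M_h$ and in $M_{2h}$. This gives $E^+=\sigma^hE^+$, a contradiction.

So $Z$ is an arc. By maximality its two neighbours are ports, and $c$ is one of them. Let $Z^+$ and $Z^-$ be the parts of $Z$ after and before $0$. We need the following claim.
\begin{equation}\label{dagger}
\text{If $c$ precedes $Z$, and $w_b\in M_j$ for the last element $j$ of $Z$, then $w_b\in M_0$.}
\end{equation}
To prove it, use the tangent basis with $t_c=w_c$. Then $\Pi_c=M_c\cap M_{c+h}$, so $E^+=\Pi_0$. Suppose that $w_b\notin M_0$. Then $Z^+$ is a fragment and $\bM_{Z^+}=E^+$. By Cramer's rule, the image of $w_b$ is proportional to a vector of $E^+$ whose coordinates are polynomials of degree at most $2$ in each $s_i$, $i\in Z^+$. Its coefficient vectors span $E^+$, by Lemma \ref{frag}(a). Similarly, the image of $w_c$ in $\bM_0$ is given by such polynomials in the $s_i$, $i\in Z^-$. So the equation $\la w_b,w_c\ra_0=0$ has degree at most $2$ in each $s_i$, and it holds for independent variables. Hence $w_c\in(E^+)^\perp=\la t_0\ra$ in $\bW$. This contradicts Lemma \ref{frag}(a), and proves (\ref{dagger}).

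In case (D), the neighbours of $Z$ are $1$ and $2$. Applying (\ref{dagger}) for $h$ and for $-h$ gives $w_1,w_2\in M_0$. So $\sigma w_1$ is a tangent form of $M_2$ that lies in $M_1$. As $r(\{0,1,2\})=5$, the space $\bM_1\cap\bM_2$ lies in $\bM_0$, and hence in the pencil of $w_2$. So $\sigma w_1$ is proportional to $w_2$, and the two forms belong to the same tangent basis. Then $E^+=\Pi_0=E^-$, a contradiction.

In case (C), use the tangent basis with $t_b=w_b$. Since $r(0,b)=5$, the port $b$ is not a neighbour of $Z$. The complement of $Z\cup\{b\}$ consists of two arcs, which contain three ports. Choose the sign of $h$ so that the arc following $b$ has at least two elements. The arc from the start of $Z$ to $b$ is then a fragment, and so $t_b\in M_b\cap M_Z\subseteq M_{b-h}$. Thus $t_h\in M_0$.

Let $a$ be the port following $Z$. Then $a$ and $b$ are extra, so $Z+S=Z\cup\{a,b\}$. If $|Z|\geq2$, this forces $b=a+h$ and $S=\{0,h,2h\}$. If $Z=\{0\}$, then $S=\{0,h,b\}$, and $|S\cap(S+h)|=2$ gives the same conclusion. As $h\neq\pm1$, we have $a\neq c$. So $a\in\{-1,-2\}$, and $c$ precedes $Z$. Since $t_b\in M_{a-h}$, (\ref{dagger}) gives $t_b\in M_0$. Hence $b=2h$ and $a=h$, so $h=-2$ and $b=-4$ in $G$. For $n\geq6$ this requires $n=6$, and then $h$ does not generate $G$.
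\end{proof}

The Penttila--Williams flock is the solution with $n=5$ of the last equation in this proof.

\begin{theorem}\label{main}
Every semifield flock over a finite field of odd order is of type {\rm (i)}, {\rm (ii)} or {\rm (iii)}.
\end{theorem}
\begin{proof}
By Theorems \ref{known} and \ref{kernel}, we may assume that $U$ spans $\F^3$, $q=3$ and $n\geq6$. By Lemmas \ref{types}--\ref{pair}, we are in case (C) or (D), and $\{0,1\}$ is a fragment. Hence $\{0,1,2\}$ is a fragment, and $M_0+M_1+M_2$ embeds in $\bW$.

In case (D), the tangent pencil $M_0\cap M_1$ would equal $M_1\cap M_2$. It would be $\sigma$-invariant, and so contain a tangent basis. Thus (C) holds, and $b=2$ because $r(0,1)=4$. In the tangent basis with $t_2=w_2$ we have $t_2\in M_0$ and $\Pi_2=M_1\cap M_2$. Therefore $M_0=\la t_0,t_1,t_2\ra$ and $\Pi_0=\la t_0,t_1\ra$. Up to equivalence $y=t^3$, and
\[
\varphi=t^2(\mu t^8+t^4+\beta t^2+\alpha),\qquad\mu\neq0 .
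\]
Since $7\cdot3^{n/2}<3^n-2$, Weil's bound shows that the second factor equals $\mu(t^4+\gamma t^2+\delta)^2$ for some $\gamma,\delta$. So $\mu$ is a non-square. Comparing coefficients gives $\gamma=\beta=0$, $\delta=-\mu^{-1}$ and $\alpha=\mu^{-1}$. This is the Cohen--Ganley flock.
\end{proof}

\section{Good eggs, ovoids and semifields}\label{eggs}

We finish by stating Theorem \ref{main} for the objects that correspond to semifield flocks. The correspondences and the names of the examples are collected in \cite{LR}.

For $q$ odd, the eggs of $\PG(4n-1,q)$ with a good element correspond to the semifield flocks over $\F_{q^n}$ whose kernel contains $\Fq$ \cite{Thas99,LaPe}. The linear flock gives the egg obtained from an elliptic quadric by field reduction.

\begin{corollary}
An egg of $\PG(4n-1,q)$, $q$ odd, with a good element is the field reduction of an elliptic quadric, or is of Kantor--Knuth, Cohen--Ganley or Penttila--Williams type. The last two types occur only for $q=3$.
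\end{corollary}

Semifield flocks also correspond to translation ovoids of the parabolic quadric \cite{BTV,Lun}.

\begin{corollary}
A translation ovoid of $Q(4,q)$, $q$ odd, is an elliptic quadric, a Kantor ovoid, a Thas--Payne ovoid, or the Penttila--Williams ovoid.
\end{corollary}

Finally, Cohen and Ganley \cite{CG} showed that a commutative semifield of rank at most two over its middle nucleus is a field when its order is even. When its order is odd, it arises from a pair $(f,g)$ as in Section \ref{prelim}.

\begin{corollary}
A finite commutative semifield of dimension at most two over its middle nucleus is isotopic to a field, a Dickson semifield, a Cohen--Ganley semifield, or the Penttila--Williams semifield of order $3^{10}$.
\end{corollary}

\end{document}
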